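\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Span}{span}
\newcommand{\Sphere}[1]{S^{#1}}

\begin{document}

\title{The growth of the degree of sphere mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a rational map from $\Sphere{2n-1}$ to $\Sphere{2N-1}$, $n\geq 2$, has degree at most $\frac12N(N-1)^{1/(n-1)}$, and that there are polynomial sphere maps of degree at least $c_n(N/\log N)^{1+1/n}$. The growth exponent of the maximal degree therefore lies between $1+\frac1n$ and $1+\frac1{n-1}$. For $n=2$ the lower exponent is raised to $\frac74$. The upper bound also holds for holomorphically nondegenerate maps into hyperquadrics, and in this class its order is optimal.
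\end{abstract}

\maketitle

\section{Introduction}

This article deals with rational maps $H$ from the unit sphere
\begin{align*}
\Sphere{2n-1}=\{z\in\C^n:\|z\|=1\}
\end{align*}
into $\Sphere{2N-1}$, where $N\geq n\geq 2$. They are called \textit{sphere maps}. If $H=P/Q$ is written in lowest terms, its \textit{degree} is $\max\{\deg P,\deg Q\}$. Forstneri\v{c} \cite{Fo89} proved that every sufficiently smooth CR map between these spheres is rational and that its degree is bounded in terms of $n$ and $N$. Let $D(n,N)$ be the largest degree which occurs. How fast $D(n,N)$ grows with $N$ is a basic question of CR complexity theory, see \cite{DA21,DL09}.

The best general estimates in the literature are quadratic in $N$. Meylan \cite{Me06} showed $D(2,N)\leq N(N-1)/2$, from which D'Angelo and Lebl \cite{DL09} deduced
\begin{align*}
D(n,N)\leq\frac{N(N-1)}{2(2n-3)}.
\end{align*}
D'Angelo conjectured the linear bounds $2N-3$ for $n=2$ and $(N-1)/(n-1)$ for $n\geq3$. These hold for monomial maps \cite{DKR03,LP12} and for maps of geometric rank one when $n\geq 3$ \cite{HJX06}. They also hold for $(n,N)=(2,3)$ \cite{Fa82} and, by recent work of Hu, Shi and Yuan \cite{HSY26}, for $(n,N)=(2,4)$.

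The aim here is to locate the actual rate of growth. Write $K(n,k)=\binom{n+k-1}{k}$ for the number of monomials of degree $k$ in $n$ variables, which is the target dimension of the homogeneous sphere map of degree $k$. The first result lowers the exponent in the degree estimate from $2$ to $1+\frac1{n-1}$.

\begin{theorem}\label{thm:upper}
Let $N\geq n\geq2$ and let $t=t(n,N)$ be the least positive integer with $K(n,t)\geq N$. The degree $d$ of a rational map $\Sphere{2n-1}\to\Sphere{2N-1}$ satisfies
\begin{align}\label{eq:upper}
d\leq\frac{tN}{n}\leq\frac12N(N-1)^{\frac1{n-1}}.
\end{align}
\end{theorem}

For $n=2$ this is Meylan's estimate. The proof uses the \textit{reflection matrix} of D'Angelo \cite{DA03}, which computes the X-variety of a map and whose rank was related to nondegeneracy conditions by Reiter \cite{Re19}. As in the earlier estimates \cite{Fo89,Me06}, the map is recovered from its restrictions to Segre varieties by Cramer's rule. The gain comes from the choice of the minors, which is made by a generic initial ideal argument and controlled by Macaulay's theorem. Such tools were applied to rank and gap problems in \cite{GLV14,GH13,GN21}. In \cite{GLV14} the exponent $\frac n{n-1}$ appears in a bound for the dimension of a linear system.

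The second result shows that the exponent in Theorem~\ref{thm:upper} cannot be lowered by more than $\frac1{n(n-1)}$, and for $n=2$ not by more than $\frac14$.

\begin{theorem}\label{thm:lower}
There are constants $c_n>0$ and $c>0$ such that the following statements hold:
\begin{itemize}
\item[(a)] For all $N\geq n\geq2$ there is a polynomial map $\Sphere{2n-1}\to\Sphere{2N-1}$ of degree at least $c_n(N/\log N)^{1+1/n}$.
\item[(b)] For all $N\geq2$ there is a polynomial map $\Sphere{3}\to\Sphere{2N-1}$ of degree at least $c\,N^{7/4}(\log N)^{-3/2}$.
\end{itemize}
\end{theorem}

Together the two theorems give:

\begin{corollary}\label{cor:exponent}
For every $n\geq2$,
\begin{align*}
1+\frac1n\leq\liminf_{N\to\infty}\frac{\log D(n,N)}{\log N}\leq\limsup_{N\to\infty}\frac{\log D(n,N)}{\log N}\leq1+\frac1{n-1},
\end{align*}
and for $n=2$ the left-hand side can be replaced by $\frac74$.
\end{corollary}

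The growth exponent is thus $1+\frac1n+O(n^{-2})$. The maximal degree is not linear in $N$ for any $n$, and it is not quadratic for any $n\geq3$. The exact exponent for fixed $n$ is not determined here.

The maps in Theorem~\ref{thm:lower} come from polynomial matrices which are isometric on the sphere. Feeding some outputs of such a matrix back into its inputs produces a sphere map in which the degrees of these outputs add up. Matrices with many outputs of high degree and few rows exist because the moments of a multinomial distribution depend polynomially on the number of trials.

If the target is allowed to be any hyperquadric, there is no degree bound at all \cite{DL11}. For \textit{holomorphically nondegenerate} maps \cite{LM17,Re19} a bound does exist, and its order can be determined exactly.

\begin{theorem}\label{thm:quadric}
Let $n\geq2$.
\begin{itemize}
\item[(a)] Every holomorphically nondegenerate rational map from $\Sphere{2n-1}$ into a hyperquadric in $\PP^N$, $N\geq n$, satisfies \eqref{eq:upper}.
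\item[(b)] For every $k\geq1$ and $N=2K(n,k)-1$ there is such a map of degree
\begin{align*}
\frac knK(n,k)+k>\frac14\cdot\frac{t(n,N)N}{n}.
\end{align*}
\end{itemize}
\end{theorem}

In particular, a proof of a smaller exponent for sphere maps would have to use more than the reflection identity and nondegeneracy.

\section{Preliminaries}

This section fixes the notation and recalls the theorem of Macaulay. Multiindices belong to $\N^n$, where $0\in\N$. The set of multiindices of length $d$ is denoted by $I(n,d)$, the unit vectors by $e_i$, and $v\cdot w=\sum v_jw_j$.

\subsection{Homogeneous coordinates}

A polynomial map is called \textit{reduced} if its components have no nonconstant common factor, that is, if its zero set has codimension at least two. Two elementary facts are used repeatedly:
\begin{itemize}
\item[(R1)] If $A$ is reduced and the polynomial map $B$ is pointwise a multiple of $A$ on a nonempty open set, then $B=cA$ for a polynomial $c$.
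\item[(R2)] A reduced map on $\C^{n+1}$, $n\geq2$, with homogeneous components remains reduced on a generic linear hyperplane.
\end{itemize}

For $Z=(z_0,\dots,z_n)$ and $W=(w_0,\dots,w_n)$ set
\begin{align*}
\langle Z,W\rangle=z_1\bar w_1+\dots+z_n\bar w_n-z_0\bar w_0,
\end{align*}
so that $\Sphere{2n-1}$ is the set of null lines in $\C^{n+1}$. The null lines of a nondegenerate indefinite Hermitian form $\langle\cdot,\cdot\rangle'$ on $\C^{N+1}$ form a \textit{hyperquadric} in $\PP^N$. It is a sphere if the signature is $(N,1)$.

A rational map of degree $d\geq1$ from $\Sphere{2n-1}$ into this hyperquadric is given by a reduced homogeneous polynomial map $F:\C^{n+1}\to\C^{N+1}$ of degree $d$ which sends null vectors to null vectors. For a sphere map $P/Q$ one obtains $F$ by homogenizing $(Q,P)$. Polarization yields the reflection identity
\begin{align}\label{eq:polar}
\langle F(Z),F(W)\rangle'=0\quad\text{whenever}\quad\langle Z,W\rangle=0.
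\end{align}

\subsection{The reflection matrix and the X-variety}\label{sec:refl}

Let $F:\C^{n+1}\to\C^{N+1}$ be any nonzero homogeneous polynomial map of degree $d$. For vectors $Z_1,\dots,Z_n\in\C^{n+1}$ expand
\begin{align}\label{eq:refl}
F(s_1Z_1+\dots+s_nZ_n)=\sum_{\alpha\in I(n,d)}F_\alpha(Z_1,\dots,Z_n)s^\alpha.
\end{align}
The vector $F_\alpha$ is homogeneous of degree $\alpha_i$ in $Z_i$. The matrix with columns $F_\alpha$ is a homogeneous version of the reflection matrix. For a sphere map and $Z_i=(\bar w_i,e_i)$ it becomes the conjugate transpose of the matrix in \cite{DA03,Re19}, up to normalizing factors and the row coming from the denominator.

For a nonzero linear form $\xi$ on $\C^{n+1}$ define
\begin{align*}
E_\xi\coloneqq\Span F(\ker\xi),\qquad\rho=\rho(F)\coloneqq\max_\xi\dim E_\xi.
\end{align*}
The $F_\alpha$ span $E_\xi$ if the $Z_i$ form a basis of $\ker\xi$. When $\xi_0\neq0$ one may take $Z_i=\xi_0e_i-\xi_ie_0$. With this choice, form a nonzero exterior product of $\rho$ columns and remove the common factor of its components. The result is a reduced homogeneous polynomial map
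\begin{align*}
\omega:(\C^{n+1})^*\to\Lambda^\rho\C^{N+1},
\end{align*}
such that on a nonempty Zariski open set $\dim E_\xi=\rho$ and $\omega(\xi)$ spans $\Lambda^\rho E_\xi$. Its degree is denoted by $\nu(F)$.

Assume now that $F$ satisfies \eqref{eq:polar}. Write $E_W$ for $E_\xi$ with $\xi=\langle\cdot,W\rangle$, and let $X_W$ be the orthogonal complement of $E_W$ with respect to $\langle\cdot,\cdot\rangle'$. The spaces $X_W$ are the fibers of the \textit{X-variety} of \cite{Fo89}, in homogeneous coordinates. By \eqref{eq:polar} one has $F(W)\in X_W$, and hence $\rho\leq N$.

\begin{definition}
The map $F$ is called \textit{holomorphically nondegenerate} if $\rho(F)=N$, that is, if $X_W=\C F(W)$ for generic $W$.
\end{definition}

For a null vector $W$ the space $E_W$ is spanned by the derivatives of $F$ at $W$ along the Segre variety $W^\perp$. The condition therefore means that the map is finitely nondegenerate at a generic point, and it agrees with the usual definition by \cite[Section 2.2]{Re19}.

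\subsection{Lexicographic segments}

Order $I(n,d)$ lexicographically, with $de_1$ as the largest element. A \textit{lexicographic segment} is a subset which contains, with each of its elements, all larger ones.

Macaulay's theorem \cite{Ma27}, see also \cite[Section 4.2]{BH98}, is needed in the following form. \textit{Let $\cB\subset I(n,m)$ and let $\cL\subset I(n,m)$ be the lexicographic segment with $|\cL|=|\cB|$. Then for every $j\geq1$ the sumset $\cL+I(n,j)$ is a lexicographic segment, and}
\begin{align}\label{eq:macaulay}
|\cL+I(n,j)|\leq|\cB+I(n,j)|.
\end{align}
The usual statement is the case $j=1$, from which the others follow by iteration.

\section{The degree estimate}

In this section Theorem~\ref{thm:upper} and Theorem~\ref{thm:quadric}(a) are proved. The degree of a map is first compared with $\nu(F)$, which is then estimated in terms of $\rho(F)$ alone.

\begin{proposition}\label{prop:dnu}
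Let $F$ be a rational map of degree $d$ from $\Sphere{2n-1}$ into a hyperquadric. If the hyperquadric is a sphere, or if $F$ is holomorphically nondegenerate, then $d\leq\nu(F)$.
\end{proposition}

\begin{proof}
Set $\kappa=N+1-\rho\geq1$. The Hermitian form and a volume form on $\C^{N+1}$ define a conjugate-linear isomorphism $*:\Lambda^\rho\C^{N+1}\to\Lambda^\kappa\C^{N+1}$. It sends $\Lambda^\rho E$ to $\Lambda^\kappa E^\perp$ for each subspace $E$ of dimension $\rho$. Hence $\eta(W)\coloneqq *\,\omega(\langle\cdot,W\rangle)$ is a holomorphic homogeneous polynomial map of degree $\nu(F)$. On a nonempty Zariski open set $\Omega$ one has $\dim X_W=\kappa$, and $\eta(W)$ spans $\Lambda^\kappa X_W$.

The null cone is Zariski dense in $\C^{n+1}$. By (R2) one can therefore fix a null vector $W\in\Omega$ such that $F(W)\neq0$ and $F|_{W^\perp}$ is reduced. Then
\begin{align*}
X_W\cap E_W=\C F(W).
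\end{align*}
Indeed, $F(W)$ belongs to both spaces because $W\in W^\perp$. The intersection consists of null vectors, so it has dimension at most one if the signature is $(N,1)$. In the nondegenerate case $X_W$ itself is a line.

Consequently there are linear forms $\lambda_1,\dots,\lambda_{\kappa-1}$ on $\C^{N+1}$ which vanish on $E_W$ and are linearly independent on $X_W$. Let $G(Z)\in\C^{N+1}$ be the contraction of $\eta(Z)$ with $\lambda_1\wedge\dots\wedge\lambda_{\kappa-1}$. The map $G$ is homogeneous of degree $\nu(F)$, and $G(W)\neq0$. If $Z\in\Omega$ and $G(Z)\neq0$, then by Cramer's rule $G(Z)$ spans the common kernel of the $\lambda_i$ in $X_Z$.

For $Z\in W^\perp$ the vector $F(Z)$ lies in $X_Z\cap E_W$, hence in this kernel. So $F$ and $G$ are proportional near $W$ in $W^\perp$. By (R1), $G=cF$ on $W^\perp$ for a nonzero polynomial $c$, which gives $d\leq\nu(F)$.
\end{proof}

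A set $\cA\subset I(n,d)$ is called \textit{strongly stable} if $\alpha\in\cA$, $\alpha_j>0$ and $i<j$ imply $\alpha+e_i-e_j\in\cA$.

\begin{lemma}\label{lem:stable}
If $\cA\subset I(n,d)$ is strongly stable and $|\cA|\leq K(n,t)$, then $\sum_{\alpha\in\cA}\alpha_n\leq t|\cA|/n$.
\end{lemma}

\begin{proof}
Let $\cL\subset I(n,d)$ be the lexicographic segment with $|\cL|=|\cA|$. For $1\leq j\leq d$ put $\cB_j=\{\alpha-je_n:\alpha\in\cA,\ \alpha_n\geq j\}$, and let $\cL_j\subset I(n,d-j)$ be the lexicographic segment with $|\cL_j|=|\cB_j|$. Strong stability gives $\cB_j+I(n,j)\subset\cA$. By \eqref{eq:macaulay} it follows that $\cL_j+I(n,j)\subset\cL$, so $\cL$ has at least $|\cB_j|$ elements with $\alpha_n\geq j$. Summation over $j$ yields
\begin{align*}
\sum_{\alpha\in\cA}\alpha_n\leq\sum_{\alpha\in\cL}\alpha_n.
\end{align*}

If $d>t$, then $\cL$ is contained in the lexicographic segment $(d-t)e_1+I(n,t)$, and subtracting $(d-t)e_1$ does not change the last sum. So one may assume $d\leq t$. For $i<n$, interchanging the entries $\alpha_i$ and $\alpha_n$ maps $\{\alpha\in\cL:\alpha_n>\alpha_i\}$ injectively into $\cL$. Thus $\sum_\cL\alpha_n\leq\sum_\cL\alpha_i$ for all $i$, and therefore $n\sum_\cL\alpha_n\leq d|\cL|\leq t|\cA|$.
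\end{proof}

\begin{proposition}\label{prop:nurho}
Let $F$ be a nonzero homogeneous polynomial map on $\C^{n+1}$. If $\rho(F)\leq K(n,t)$, then $\nu(F)\leq t\rho(F)/n$.
\end{proposition}

\begin{proof}
Regard the $F_\alpha$ in \eqref{eq:refl} as vectors over the field of rational functions of $Z_1,\dots,Z_n$. Let $\cA$ be the set of all $\alpha$ for which $F_\alpha$ is not a linear combination of the $F_\beta$ with $\beta>\alpha$. The columns indexed by $\cA$ form a basis of the column space, so $|\cA|=\rho$.

The set $\cA$ is strongly stable. This is an instance of Galligo's theorem, see \cite{Gr98}, and can be verified directly. For $i<j$ apply the derivation $\partial=Z_j\cdot\partial/\partial Z_i$ to \eqref{eq:refl}. On the left-hand side it acts as $s_i\,\partial/\partial s_j$, and hence
\begin{align*}
\partial F_\alpha=(\alpha_j+1)F_{\alpha'},\qquad\alpha'\coloneqq\alpha-e_i+e_j,
\end{align*}
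where $F_{\alpha'}=0$ if $\alpha_i=0$. Suppose that $\alpha\notin\cA$ and $\alpha_i>0$. Differentiating a relation $F_\alpha=\sum_{\beta>\alpha}c_\beta F_\beta$ expresses $F_{\alpha'}$ in terms of the $F_\beta$ and $F_{\beta'}$ with $\beta>\alpha$. All these indices are larger than $\alpha'$, so $\alpha'\notin\cA$. This proves strong stability.

Now consider the linear form $\xi=\det(Z_1,\dots,Z_n,\cdot)$. The linearly dependent tuples $(Z_1,\dots,Z_n)$ form a set of codimension two, and on its complement $(Z_1,\dots,Z_n)\mapsto\xi$ is a submersion. Hence $\omega(\xi)$ is reduced as a polynomial map of $Z_1,\dots,Z_n$. By (R1),
\begin{align}\label{eq:minor}
\bigwedge_{\alpha\in\cA}F_\alpha(Z_1,\dots,Z_n)=c(Z_1,\dots,Z_n)\,\omega(\xi)
\end{align}
for a nonzero polynomial $c$. Comparing the degrees in $Z_n$ gives $\nu(F)\leq\sum_{\alpha\in\cA}\alpha_n$, and Lemma~\ref{lem:stable} applies.
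\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper} and Theorem~\ref{thm:quadric}(a)]
Since $\rho\leq N\leq K(n,t)$, Propositions~\ref{prop:dnu} and~\ref{prop:nurho} give $d\leq tN/n$. The inequality of arithmetic and geometric means shows $(n-1)!\leq(n/2)^{n-1}$. By the minimality of $t$,
\begin{align*}
N-1\geq K(n,t-1)=\frac{t(t+1)\cdots(t+n-2)}{(n-1)!}\geq\Bigl(\frac{2t}{n}\Bigr)^{n-1},
\end{align*}
which is the second inequality in \eqref{eq:upper}.
\end{proof}

\section{Nondegenerate maps into hyperquadrics}

This section contains the proof of Theorem~\ref{thm:quadric}(b). The starting point is a map $g$ for which Proposition~\ref{prop:nurho} is an equality.

Set $K=K(n,k)$, and let $\cS$ be the space of homogeneous polynomials of degree $k$ on $\C^{n+1}$. The restriction of $\cS$ to a hyperplane has dimension $K$. For a fixed hyperplane, the tuples $g=(g_0,\dots,g_K)\in\cS^{K+1}$ whose restrictions fail to span this space form a variety of codimension two. By counting dimensions, a generic $g$ has the property that
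\begin{align*}
B\coloneqq\{[\xi]:\dim E_\xi<K\}
\end{align*}
has codimension at least two in the dual projective space. Here $E_\xi$ and $\omega$ refer to $g$. Fix such a $g$ which is also reduced and has $g_K$ irreducible.

For this map $\cA=I(n,k)$, and the left-hand side of \eqref{eq:minor} vanishes only in codimension at least two. So $c$ is constant and
\begin{align*}
\nu(g)=\sum_{\alpha\in I(n,k)}\alpha_n=\frac{kK}{n}.
\end{align*}
Identify $\Lambda^K\C^{K+1}$ with $\C^{K+1}$, so that $E_\xi=\{\lambda:\lambda\cdot\omega(\xi)=0\}$ for $[\xi]\notin B$. Then $f(W)\coloneqq\overline{\omega(\langle\cdot,W\rangle)}$ is a reduced holomorphic polynomial map, homogeneous of degree $kK/n$, and
\begin{align}\label{eq:pair}
f(W)\cdot\overline{g(Z)}=0\quad\text{whenever}\quad\langle Z,W\rangle=0.
\end{align}

\begin{lemma}\label{lem:relations}
Let $Z$ be generic. Up to a factor, the only linear relation among the components of $g$ on $Z^\perp$ is $\overline{f(Z)}\cdot g=0$, and the only one among the components of $f$ on $Z^\perp$ is $\overline{g(Z)}\cdot f=0$.
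\end{lemma}

\begin{proof}
The first statement holds because $\rho(g)=K$. For the second, let $\Pi\cong\PP^{n-1}$ be the set of all $[\xi]$ with $\xi(Z)=0$. For generic $Z$ the set $B\cap\Pi$ has codimension at least two in $\Pi$. In particular it is empty if $n=2$.

Suppose that $\bar\lambda\cdot f=0$ on $Z^\perp$. Then $\lambda\in E_\xi$ for all $[\xi]\in\Pi\setminus B$. For these $\xi$ there is a unique linear functional $\mu_\xi$ on $\cS$ which vanishes on the multiples of $\xi$ and satisfies $\mu_\xi(g_j)=\lambda_j$ for all $j$. It depends holomorphically on $[\xi]$. By Hartogs' theorem it extends to the compact manifold $\Pi$, so it is a constant functional $\mu$.

The functional $\mu$ annihilates the multiples of all $\xi$ with $\xi(Z)=0$, and these span the space of elements of $\cS$ vanishing at $Z$. Hence $\mu$ is a multiple of the evaluation at $Z$, and $\lambda\in\C g(Z)$.
\end{proof}

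\begin{proof}[Proof of Theorem~\ref{thm:quadric}(b)]
Suppose that $g_K$ divides all of $f_0,\dots,f_{K-1}$. Then \eqref{eq:pair} shows that $g_K$ vanishes on $W^\perp$ whenever $g_K(W)=0$ and $f(W)\neq0$. These are infinitely many hyperplanes, which is impossible. After renumbering the first $K$ components of $f$ and $g$, one may thus assume that $f_0$ and $g_K$ are coprime.

Write the vectors of $\C^{2K}$ as $v=(a,b,b',c)\in\C\times\C^{K-1}\times\C^{K-1}\times\C$, and use the Hermitian form $\langle v,v\rangle'=2\re(c\bar a+b\cdot\bar b')$. Define
\begin{align*}
F\coloneqq\bigl(f_0g_K,\ g_K(f_1,\dots,f_{K-1}),\ f_0(g_1,\dots,g_{K-1}),\ f_Kg_K+f_0g_0\bigr).
\end{align*}
One computes $\langle F,F\rangle'=2\re\bigl(\bar f_0g_K\,(f\cdot\bar g)\bigr)$, which vanishes on null vectors by \eqref{eq:pair}.

An irreducible common factor of the components of $F$ would divide exactly one of $f_0$ and $g_K$. In the first case it would divide all $f_j$, and in the second case all $g_j$. So $F$ is reduced, and its degree is $kK/n+k$.

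To prove nondegeneracy, take $Z$ generic. By (R2), $f_0$ and $g_K$ remain coprime on $Z^\perp$. A linear relation on $Z^\perp$ among the first $2K-1$ components of $F$ reads
\begin{align*}
g_K\sum_{j=0}^{K-1}a_jf_j+f_0\sum_{j=1}^{K-1}b_jg_j=0.
\end{align*}
It forces $\sum b_jg_j$ to be a constant multiple of $g_K$ on $Z^\perp$. This is a relation which does not involve $g_0$. As $f_0(Z)\neq0$, Lemma~\ref{lem:relations} shows that all $b_j$ vanish. Then $\sum a_jf_j=0$ is a relation which does not involve $f_K$, and as $g_K(Z)\neq0$, all $a_j$ vanish. Hence $\rho(F)=2K-1=N$.

Finally, the subsets $ke_1+I(n,k)$ and $ke_2+I(n,k)$ of $I(n,2k)$ have exactly one common element. So $N\leq K(n,2k)$, which gives $t(n,N)\leq2k$ and $t(n,N)N/n<4kK/n$.
\end{proof}

\section{Constructions for sphere maps}

This section develops the tools for Theorem~\ref{thm:lower}. They concern polynomial matrices $\Phi(z)$ with $r$ columns which satisfy $\|\Phi(z)u\|=\|u\|$ for $z\in\Sphere{2n-1}$ and $u\in\C^r$. Only the linear span of the rows of $\Phi$ will matter.

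\subsection{Admissible spaces}

A \textit{row} is a holomorphic polynomial $\phi(z,u)$ on $\C^n\times\C^r$ which is linear in $u$. The sign $\equiv$ denotes equality on $\Sphere{2n-1}\times\C^r$. A \textit{Hermitian expression} in a vector space $\cU$ of rows is a finite sum $\sum a_{ij}\phi_i\bar\phi_j$, where $\phi_i\in\cU$ and $(a_{ij})$ is a constant Hermitian matrix.

\begin{definition}
A complex vector space $\cU$ of rows is called \textit{admissible} if it contains $u_1,\dots,u_r$ and is spanned by finitely many rows $\phi_j$ with $\sum|\phi_j|^2\equiv\|u\|^2$.
\end{definition}

The span of $u_1,\dots,u_r$ is admissible. Direct sums of admissible spaces in disjoint sets of variables $u$ are admissible, and setting some of the variables equal to zero preserves admissibility.

If the $\phi_j$ span $\cU$, then the matrix of $\sum|\phi_j|^2$ with respect to a basis of $\cU$ is positive definite. So for every Hermitian expression $\Theta$ in $\cU$ and every sufficiently small $\varepsilon>0$ there is a basis $(\phi_j')$ of $\cU$ with
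\begin{align}\label{eq:perturb}
\sum|\phi_j|^2-\varepsilon\Theta=\sum|\phi_j'|^2.
\end{align}

\begin{lemma}\label{lem:adjoin}
Let $\cU$ be admissible.
\begin{itemize}
\item[(a)] If $\psi_1,\dots,\psi_s$ are rows and $\sum|\psi_i|^2\equiv\Theta$ for a Hermitian expression $\Theta$ in $\cU$, then $\cU+\Span\{\psi_i\}$ is admissible.
\item[(b)] The space $\cU$ remains admissible after an invertible linear change of the variables $u$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:perturb} one has $\|u\|^2\equiv\sum|\phi_j'|^2+\varepsilon\sum|\psi_i|^2$, which proves (a). For an invertible matrix $A$ write $\|Au\|^2\equiv\varepsilon\sum|\phi_j|^2+(\|Au\|^2-\varepsilon\|u\|^2)$. For small $\varepsilon>0$ the last term is a sum of squared moduli of linear forms in $u$, and these belong to $\cU$. This proves (b).
\end{proof}

For $\psi_i=z_i\phi$ with $\phi\in\cU$, part (a) is D'Angelo's tensor operation \cite{DA88} followed by a juxtaposition, see \cite{DL09}.

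\subsection{Substitution}

The next lemma feeds outputs of an isometric matrix back into its inputs. Feedback of this kind is familiar from transfer function realizations on the ball \cite{BTV01}.

\begin{definition}
A \textit{chain over $\cU$} with exponents $\beta_1,\dots,\beta_s\in\N^n$ is a sequence of rows $\psi_1,\dots,\psi_s$ of the form
\begin{align*}
\psi_i=z^{\beta_i}\chi_i,\qquad\chi_i\in\cU+\Span\{\psi_1,\dots,\psi_{i-1}\}.
\end{align*}
\end{definition}

\begin{lemma}\label{lem:subst}
Let $\cY$ be an admissible space in the variables $v\in\C^s$ which contains $z^{\beta_1}v_1,\dots,z^{\beta_s}v_s$. Let $\cU$ be admissible and let $\psi_1,\dots,\psi_s$ be a chain over $\cU$ with exponents $\beta_1,\dots,\beta_s$. Then $\cU$ and the $\psi_i$ are contained in an admissible space of dimension at most $\dim\cU+\dim\cY$.
\end{lemma}

\begin{proof}
By \eqref{eq:perturb} there are $\delta>0$ and a basis $(y_j)$ of $\cY$ with
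\begin{align*}
\sum_j|y_j(z,v)|^2+\delta\sum_i|z^{\beta_i}v_i|^2\equiv\|v\|^2.
\end{align*}
For $\varepsilon>0$ substitute $v_i=\varepsilon^i\chi_i(z,u)$. Then $y_j$ becomes a row $\tilde y_j(z,u)$, and $z^{\beta_i}v_i$ becomes $\tilde\psi_i\coloneqq\varepsilon^i\psi_i$. In particular $\psi_i\in\Span\{\tilde y_j\}$. Let the rows $\phi_l$ span $\cU$ and satisfy $\sum|\phi_l|^2\equiv\|u\|^2$. One obtains
\begin{align*}
\|u\|^2\equiv\sum_j|\tilde y_j|^2+\Bigl(\sum_l|\phi_l|^2+\delta\sum_i|\tilde\psi_i|^2-\sum_i|\varepsilon^i\chi_i|^2\Bigr).
\end{align*}

Each $\varepsilon^i\chi_i$ is a linear combination of the $\phi_l$ and of $\tilde\psi_1,\dots,\tilde\psi_{i-1}$ with coefficients of size $O(\varepsilon)$, while $\delta$ does not depend on $\varepsilon$. For small $\varepsilon$ the term in parentheses is therefore a positive definite Hermitian form, evaluated at the vector with entries $\phi_l$ and $\tilde\psi_i$. So it is a sum of squared moduli of rows which span $\cU+\Span\{\psi_i\}$. This shows that $\cU+\Span\{\tilde y_j\}$ is admissible.
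\end{proof}

\begin{corollary}\label{cor:close}
Let $\cY$ be as in Lemma~\ref{lem:subst}. For every $N>\dim\cY$ there is a polynomial map $\Sphere{2n-1}\to\Sphere{2N-1}$ of degree at least $|\beta_1|+\dots+|\beta_s|$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:subst} with $r=1$, $\cU=\C u$ and $\psi_i=z^{\beta_1+\dots+\beta_i}u$. By \eqref{eq:perturb} with $\Theta=0$, the resulting space has a basis consisting of at most $N$ rows $H_j(z)u$, with $\sum|H_j|^2=1$ on the sphere. The monomial $z^{\beta_1+\dots+\beta_s}$ is a linear combination of the $H_j$. After adding zero components, $H=(H_j)$ is the required map.
\end{proof}

\subsection{Multinomial moments}

Write $(m)_j=m(m-1)\cdots(m-j+1)$ and $(\alpha)_\beta=\prod_i(\alpha_i)_{\beta_i}$, and set $x_i=|z_i|^2$. Applying $x^\beta\partial_x^\beta$ to $(x_1+\dots+x_n)^m$ shows that on the sphere
\begin{align}\label{eq:moment}
\sum_{|\alpha|=m}\binom m\alpha(\alpha)_\beta\,x^\alpha=(m)_{|\beta|}\,x^\beta,\qquad m\in\N,\quad\beta\in\N^n.
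\end{align}

\begin{lemma}\label{lem:moment}
Let $R(\alpha)$ be a polynomial of degree at most $\ell$ in $\alpha=(\alpha_1,\dots,\alpha_n)$, whose coefficients are rows. Suppose that the admissible space $\cU$ contains $z^\alpha R(\alpha)$ for all $|\alpha|\leq2\ell$. Then for every $m$ the space $\cU+\Span\{z^\alpha R(\alpha):|\alpha|=m\}$ is admissible.
\end{lemma}

\begin{proof}
For real $\alpha$ the function $|R(\alpha)|^2$ is a polynomial in $\alpha$ of degree at most $2\ell$. Expand it in the basis $(\alpha)_\beta$. By \eqref{eq:moment}, for fixed $z\in\Sphere{2n-1}$ and fixed $u$ the sum
\begin{align*}
\Sigma_m\coloneqq\sum_{|\alpha|=m}\binom m\alpha|z^\alpha R(\alpha)|^2
\end{align*}
is a polynomial in $m$ of degree at most $2\ell$. Lagrange interpolation gives $\Sigma_m\equiv\sum_{j=0}^{2\ell}c_j\Sigma_j$, with real numbers $c_j$ which depend only on $m$ and $\ell$. The right-hand side is a Hermitian expression in $\cU$, so Lemma~\ref{lem:adjoin}(a) applies.
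\end{proof}

The following example shows the mechanism in its simplest form.

\begin{example}
Let $n=2$ and let $R$ be the polynomial of degree at most two in $\alpha_1$ which takes the values $v_0,v_1,v_2$ at $\alpha_1=0,1,2$. The $45$ rows $z^\alpha v_i$ with $|\alpha|\leq4$ span an admissible space, by Lemma~\ref{lem:moment} with $\ell=0$. For any $M\geq2$, the same lemma allows one to adjoin the $M+1$ rows $z^\alpha R(\alpha)$ with $|\alpha|=M$. Among them are $z_2^Mv_0$, $z_1z_2^{M-1}v_1$ and $z_1^2z_2^{M-2}v_2$. Corollary~\ref{cor:close} gives $D(2,M+47)\geq3M$.
\end{example}

\section{Sphere maps of large degree}

In this section Theorem~\ref{thm:lower}(a) is proved. Lemma~\ref{lem:moment} is applied on all dyadic scales, and each scale supplies the hypothesis for the next one. The box $\{0,\dots,k-1\}^n$ is denoted by $[0,k)^n$.

\begin{proposition}\label{prop:box}
Let $k=2^h$ with $h\in\N$. There is an admissible space in the variables $(v_\alpha)_{\alpha\in[0,k)^n}$ which contains all rows $z^\alpha v_\alpha$ and has dimension at most $(h+1)(5nk)^n$.
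\end{proposition}

\begin{proof}
Consider the polynomial
\begin{align*}
R_k(\alpha)=\sum_{\beta\in[0,k)^n}u_\beta\,\alpha^\beta,
\end{align*}
whose coefficients $u_\beta$ are independent variables. It is shown by induction on $h$ that there is an admissible space $\cU_k$ of dimension at most $(h+1)(5nk)^n$ which contains $z^\alpha R_k(\alpha)$ for all $|\alpha|\leq4nk$.

For $k=1$ take the span of the rows $z^\alpha u_0$ with $|\alpha|\leq4n$. It is admissible by Lemma~\ref{lem:moment} with $\ell=0$, and its dimension is at most $(4n+1)^n\leq(5n)^n$.

For the step from $k$ to $2k$ write
\begin{align*}
R_{2k}(\alpha)=\sum_{\epsilon\in\{0,1\}^n}\alpha^{k\epsilon}R_k^\epsilon(\alpha),
\end{align*}
where the $R_k^\epsilon$ are copies of $R_k$ in disjoint sets of variables. For fixed $\alpha$ the factors $\alpha^{k\epsilon}$ are constants. So the direct sum of the corresponding $2^n$ copies of $\cU_k$, which is admissible, contains $z^\alpha R_{2k}(\alpha)$ for all $|\alpha|\leq4nk$. Since $\deg R_{2k}\leq2nk$, Lemma~\ref{lem:moment} allows one to adjoin these rows for all $|\alpha|\leq8nk$. The resulting space $\cU_{2k}$ satisfies
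\begin{align*}
\dim\cU_{2k}\leq2^n(h+1)(5nk)^n+(8nk+1)^n\leq(h+2)(10nk)^n,
\end{align*}
which completes the induction.

The polynomial $R_k$ is determined by its values on $[0,k)^n$. Hence $v_\alpha=R_k(\alpha)$ is an invertible linear change of variables, and Lemma~\ref{lem:adjoin}(b) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
For large $N$ take the largest $k=2^h$ with $(h+1)(5nk)^n<N$. Then $h\leq\log_2N$ and $N\leq(h+2)(10nk)^n$, so $k^n\geq c_n'N/\log N$ with a constant $c_n'>0$. Proposition~\ref{prop:box} and Corollary~\ref{cor:close} give a polynomial map $\Sphere{2n-1}\to\Sphere{2N-1}$ of degree at least
\begin{align*}
\sum_{\alpha\in[0,k)^n}|\alpha|=\frac n2k^n(k-1)\geq c_n\Bigl(\frac N{\log N}\Bigr)^{1+\frac1n}.
\end{align*}
The finitely many remaining values of $N$ are covered by the linear embedding, after decreasing $c_n$.
\end{proof}

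\section{Maps of the three-sphere}

In this section $n=2$, and Theorem~\ref{thm:lower}(b) is proved. The letter $C$ denotes absolute constants.

For $n=2$ there are only $M+1$ multiindices of length $M$, so it pays to adjoin a single level $|\alpha|=M$ with $M$ large. For a polynomial $R$ in one variable with $r$ coefficients, the hypothesis of Lemma~\ref{lem:moment} involves about $2r^2$ rows. This number will be reduced to the order $r^{4/3}$, up to logarithms. The first step is to make long chains available at low cost.

\begin{lemma}\label{lem:chains}
Let $k\geq2$ be a power of two and let $\cU$ be admissible. Consider a chain over $\cU$ of length $s$ whose exponents have both entries in $[k,8k)$. Then $\cU$ and the chain are contained in an admissible space of dimension at most $\dim\cU+C(s+k^2)\log k$.
\end{lemma}

\begin{proof}
Assume first that $s\leq k^2/4$. The exponents are split successively as $\beta_i=\beta_i'+\beta_i''$, with $\beta_i'\in[0,k)^2$, in such a way that all $2s$ multiindices $\beta_i',\beta_i''$ are distinct. This is possible because at step $i$ at most $4(i-1)+1<k^2$ choices of $\beta_i'$ are excluded.

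Inserting $z^{\beta_i'}\chi_i$ before $\psi_i$ gives a chain with distinct exponents in $[0,8k)^2$. Take the space of Proposition~\ref{prop:box} for $8k$, set the unused variables equal to zero, and apply Lemma~\ref{lem:subst}. The dimension increases by at most $Ck^2\log k$.

A longer chain is cut into at most $4s/k^2+1$ consecutive pieces of length at most $k^2/4$, which are treated one after the other.
\end{proof}

For finite sequences of rows $p=(p_0,p_1,\dots)$ and $q=(q_0,q_1,\dots)$, and for $\gamma\in\R$, define
\begin{align*}
p[s]\coloneqq\sum_a(s)_a\,p_a,\qquad B_\gamma(p,q)\coloneqq\sum_{a,b}(\gamma)_{a+b}\,x_1^ax_2^b\,p_a\bar q_b.
\end{align*}
For $m\in\N$ the identity \eqref{eq:moment} gives
\begin{align}\label{eq:binomial}
B_m(p,q)\equiv\sum_{s=0}^m\binom ms x_1^sx_2^{m-s}\,p[s]\,\overline{q[m-s]}.
\end{align}
In the next proof $B_M(p,q)$ is cut into small blocks of the same type with distinct parameters $\gamma$, and all blocks are treated by a single interpolation. Packing many products into one polynomial identity is a familiar device in the theory of computation, see for example \cite{FY92}.

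\begin{proposition}\label{prop:long}
Let $h\geq1$, $r=8^h$ and $M\geq r$. There is an admissible space in the variables $u_0,\dots,u_{r-1}$, of dimension at most $M+Ch^216^h$, which contains for each $0\leq s<r$ a row $z^{\beta_s}u_s$ with $|\beta_s|\geq M$.
\end{proposition}

\begin{proof}
Set $\tau=2^h$ and $k=\tau^2$, so that $r=\tau k$, and write $w=(z_1z_2)^k$. Let $R$ be the polynomial in one variable of degree less than $r$ with $R(s)=u_s$ for $0\leq s<r$. Expand it in two ways,
\begin{align*}
R(s)=p[s]=q[M-s].
\end{align*}
Here $p_a$ and $q_b$ are linear forms in $u$, and they vanish for indices $\geq r$. The rows to be adjoined are
\begin{align*}
\psi_s\coloneqq w^{2\tau}z_1^sz_2^{M-s}R(s),\qquad0\leq s\leq M.
\end{align*}
For $s<r$ they have the required form, and by \eqref{eq:binomial},
\begin{align}\label{eq:target}
\sum_{s=0}^M\binom Ms|\psi_s|^2\equiv|w|^{4\tau}B_M(p,q).
\end{align}
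The rest of the proof has three steps.

\smallskip
\textbf{(A)} \textit{Decomposition into blocks.} For $0\leq I,J<\tau$ put
\begin{align*}
\sigma_{IJ}=Ik+J(k+1),\qquad\mu_{IJ}=z_1^{Ik}z_2^{J(k+1)},
\end{align*}
and define the sequences of rows
\begin{align*}
p^{IJ}=\bigl(w^{2\tau-1}\mu_{IJ}\,p_{Ik+a}\bigr)_{0\leq a<k},\qquad
q^{IJ}=\bigl(w^{2\tau-1}\mu_{IJ}\,q_{J(k+1)+b}\bigr)_{0\leq b\leq k}.
\end{align*}
Since $(M)_{\sigma+j}=(M)_\sigma(M-\sigma)_j$, it follows that
\begin{align}\label{eq:blocks}
|w|^{4\tau-2}B_M(p,q)=\sum_{I,J}(M)_{\sigma_{IJ}}\,B_{M-\sigma_{IJ}}(p^{IJ},q^{IJ}).
\end{align}
The $\tau^2=k$ numbers $\sigma_{IJ}$ are distinct, because $J$ is the remainder of $\sigma_{IJ}$ modulo $k$.

\smallskip
\textbf{(B)} \textit{Interpolation.} Let $\hat p(\gamma)$ and $\hat q(\gamma)$ be the polynomials in $\gamma$ of degree less than $k$ which take the values $p^{IJ}$ and $q^{IJ}$ at $\gamma=M-\sigma_{IJ}$. For each $\gamma$ their entries are linear combinations of the entries of the $p^{IJ}$ and $q^{IJ}$.

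For real $\gamma$ the expression $B_\gamma(\hat p(\gamma),\hat q(\gamma))$ is a polynomial in $\gamma$ of degree at most $(2k-1)+2(k-1)<4k$. Each of its values is thus a linear combination, with real constant coefficients, of its values at $\gamma=0,\dots,4k-1$. By \eqref{eq:blocks} and \eqref{eq:binomial} there are real numbers $c_m$ such that
\begin{align}\label{eq:compress}
|w|^{4\tau}B_M(p,q)=|w|^2\sum_{m=0}^{4k-1}c_mB_m(\hat p(m),\hat q(m))\equiv\sum_{m=0}^{4k-1}\sum_{s=0}^mc_m\binom ms\phi_{ms}\overline{\phi_{ms}'},
\end{align}
where
\begin{align*}
\phi_{ms}=wz_1^sz_2^{m-s}\,\hat p(m)[s],\qquad\phi_{ms}'=wz_1^sz_2^{m-s}\,\hat q(m)[m-s].
\end{align*}
There are at most $20k^2$ of these rows. Taking real parts in \eqref{eq:compress} shows that the left-hand side of \eqref{eq:target} agrees on the sphere with a Hermitian expression in their span.

\smallskip
\textbf{(C)} \textit{A chain containing the rows $\phi_{ms}$ and $\phi_{ms}'$.} Call the multiplication of a row by one of the monomials $w$, $wz_1^k$, $wz_2^{k+1}$ a \textit{step}. Fix $a<r$ and let $I=\lfloor a/k\rfloor$. For $0\leq i\leq h$ and for the multiples $J$ of $2^i$ with $0\leq J<\tau$, define
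\begin{align*}
\theta_{iJ}=w^{2\tau-2^i}\mu_{IJ}\,p_a.
\end{align*}
The row $\theta_{h0}=w^\tau z_1^{Ik}p_a$ arises from $p_a$ in $\tau$ steps. For $i<h$, exactly one element $J'$ of $\{J,J-2^i\}$ is a multiple of $2^{i+1}$. The row $\theta_{iJ}$ arises from $\theta_{i+1,J'}$ in $2^i$ steps, all by $w$ if $J'=J$ and all by $wz_2^{k+1}$ otherwise.

Each value of $i$ thus accounts for $\tau$ steps. After $(h+1)\tau$ steps one has all rows $\theta_{0J}$, and these are the entries of the sequences $p^{IJ}$ which come from $p_a$. The entries which come from $q_b$ are obtained in the same way, with the roles of $I$ and $J$, and those of $wz_1^k$ and $wz_2^{k+1}$, exchanged.

In total $2r(h+1)\tau=2(h+1)k^2$ steps produce all nonzero entries of the $p^{IJ}$ and $q^{IJ}$. Each of the rows $\phi_{ms}$ and $\phi_{ms}'$ is a linear combination of these entries, multiplied by $wz_1^sz_2^{m-s}$. All monomials used here have both exponents in $[k,8k)$. So the rows $\phi_{ms}$ and $\phi_{ms}'$ belong to a chain over $\Span\{u_0,\dots,u_{r-1}\}$ of length at most $(2h+22)k^2$, to which Lemma~\ref{lem:chains} applies. They therefore lie in an admissible space of dimension at most $Ch^2k^2=Ch^216^h$.

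\smallskip
By (B) and Lemma~\ref{lem:adjoin}(a), the $M+1$ rows $\psi_s$ can be adjoined to this space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $C\geq1$ be the constant of Proposition~\ref{prop:long}. For large $N$ let $h$ be the largest integer with $Ch^216^h<N/2$, and set $M=\lfloor N/2\rfloor$. Then $M\geq8^h$, and $16^h\geq c'N/(\log N)^2$ with a constant $c'>0$. Proposition~\ref{prop:long} and Corollary~\ref{cor:close} give a polynomial map $\Sphere3\to\Sphere{2N-1}$ of degree at least
\begin{align*}
8^hM=(16^h)^{3/4}M\geq c\,N^{7/4}(\log N)^{-3/2}.
\end{align*}
The remaining values of $N$ are again covered by the linear embedding.
\end{proof}

\end{document}
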